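\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\B{\mathbb B}\def\P{\mathbb P}
\def\Sym{\operatorname{Sym}}\def\Tr{\operatorname{Tr}}\def\supp{\operatorname{supp}}
\def\hZ{\widehat Z}\def\hf{\hat f}

\title[Rigidity of essential singularities]{Rigidity of essential singularities and a cross theorem for arbitrary compact targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32D15, 32H04; Secondary 32J18}
\keywords{Hartogs' theorem, meromorphic mapping, Hopf manifold, Gauduchon metric, cross theorem}

\begin{document}

\begin{abstract}
Let $Z$ be any compact complex manifold of dimension $N\ge2$. We prove that Hartogs' extension theorem holds, up to finitely many singular points, for meromorphic mappings from $N$-dimensional Stein manifolds to $Z$. This was conjectured by Ivashkovich and Shiffman. We then show that the singular points are rigid. They occur only if $\pi_1(Z)$ is finite-by-$\Z$, and near each of them the mapping is invariant under a contracting correspondence. If $Z$ has no rational curves, they occur exactly when $Z$ is of Hopf type. We deduce a cross theorem whose target need not have the Hartogs extension property.
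\end{abstract}
\maketitle

\section{Introduction}

Throughout, manifolds have countable topology, $\Delta$ is the unit disc, and $Z$ is a compact connected complex manifold of dimension $N\ge2$. Nothing else is assumed about $Z$. We study the following

\medskip
\noindent{\bf PROBLEM.} {\it Let $f$ be a mapping into $Z$ which is meromorphic outside a compact set, or separately holomorphic on a cross. How far does $f$ extend? What do its singularities look like, and which manifolds $Z$ allow them?}
\medskip

Two lines of research lead to this question. The first is the theory of separately holomorphic mappings. After the work of Hartogs, Bernstein, Siciak and Zahariuta on functions, cross theorems for mappings were proved by Shiffman \cite{Sh2}, Alehyane--Zeriahi \cite{AZ} and Nguy\^en \cite{Ng}. In \cite{Ng} the source manifolds are arbitrary, but the target must have the Hartogs extension property. This already excludes the Hopf manifold $(\C^N\setminus\{0\})/(x\sim x/2)$, whose defining projection has an essential singularity at the origin.

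The second is the extension theory of meromorphic mappings. Ivashkovich \cite{Iv1} proved the Hartogs theorem for compact K\"ahler targets. In \cite{Iv2} he treated targets with a pluriclosed metric and obtained an extension outside a small closed set. He showed that this set is analytic when the target is a surface, and left its analyticity open in general. For arbitrary $Z$, compact singularities are removable when the source has dimension larger than $N$ (Stein, Chazal \cite{Cha}). When the source has dimension smaller than $N$, spheres and Cantor sets of singular points can appear (see \cite{IS,Iv2}).

In the remaining case of equal dimensions, Ivashkovich and Shiffman \cite{IS} treated $N=3$. They conjectured that in every dimension only finitely many singular points remain, each surrounded by a sphere whose image is not homologous to zero. If such a sphere is holomorphically embedded, then $Z$ is described by Kato's theory \cite{Ka}. For general mappings, the restriction on $Z$ recorded in \cite{IS} is $b_1(Z)\ne0$. Extension criteria in terms of volume are given in \cite{Ne}.

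We prove the conjecture of \cite{IS} and show that one singular point forces $Z$ and $f$ to resemble the Hopf example. Among manifolds without rational curves we determine all the exceptions to Hartogs' theorem. We also obtain a cross theorem valid for every $Z$.

Let us explain the main difficulty. If $\gamma$ is a Gauduchon form, each piece of the singular set carries a nonzero period of $d^c\gamma^{N-1}$. Finiteness follows if these periods stay away from zero, and this is the last step in \cite{IS}. But when $b_1(Z)\ge2$ the group of periods may be dense in $\R$, so an argument is needed even for $N=3$. We lift $f$ to an abelian covering of $Z$, where an exponential weight makes $\gamma^{N-1}$ strictly plurinegative. The lift then has finite valence, and it covers one end of the covering. Our structural results all come from this fact.

The results are stated in Section 2. Sections 3 and 4 are preparatory and follow the scheme of \cite{Iv2}. We give their proofs because the cycle spaces of \cite{Iv2} require holomorphic boundary values, which cannot be arranged when $N\ge4$. Sections 5 and 6 contain the covering argument and the proof of Theorem A. Section 7 is devoted to crosses.

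\section{Preliminaries and statement of the main results}

\subsection{Meromorphic mappings}
Put $k=N-1$ and $d^c=\frac{i}{2\pi}(\bar\partial-\partial)$. By Gauduchon's theorem \cite{Ga} we may fix a Hermitian form $\gamma$ on $Z$ such that
\[
\Omega:=\gamma^k\quad\text{satisfies}\quad dd^c\Omega=0.
\]
Let $f:M\to Z$ be meromorphic, and let $p_1,p_2$ be the projections of a desingularization of its graph. We put $f^*=p_{1*}p_2^*$ on forms. On integral homology we put $f_*=p_{2*}p_1^!$, where $p_1^!$ is the Gysin map. These operations are dual. If $Z$ contains no rational curve, then $f$ is holomorphic, by Hironaka's elimination of indeterminacy.

We call a closed subset of a manifold {\it thin} if its Hausdorff codimension is at least $2$. Closed pluripolar sets are thin. The complement of a thin set in a connected manifold is connected, and its fundamental group maps onto that of the manifold. This map is an isomorphism if the codimension exceeds $2$.

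A mapping from a manifold of dimension $d\ge N$ to $Z$ is {\it almost meromorphic} if it is meromorphic outside a closed set of Hausdorff dimension at most $2(d-N)$. Its {\it singular set} $S(f)$ consists of the points near which it has no meromorphic extension. Such mappings satisfy the identity principle. Their restrictions to almost all parallel planes of a given dimension $\ge N$ are almost meromorphic \cite{Ma}.

We embed the symmetric product $\Sym^m\C^l$ as an affine variety by the power sums of degree at most $m$. For standard facts on analytic sets and cycles we refer to \cite{Ba,Chi}.

\subsection{Manifolds of Hopf type}
\begin{defi}
$Z$ is {\rm of Hopf type} if $Z=(Y\setminus\{o\})/\langle\tau\rangle$, where $Y$ is a normal complex space, $\tau$ is an automorphism of $Y$ whose iterates converge locally uniformly to the point $o$, and there is a finite holomorphic germ $(\C^N,0)\to(Y,o)$.
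\end{defi}
Primary Hopf manifolds correspond to $Y=\C^N$. The finite germ, followed by the projection, is a holomorphic mapping of a punctured ball to $Z$. It takes every value infinitely often near $0$, so it has no meromorphic extension.

\subsection{Crosses}
For a subset $A$ of a complex manifold $D$, let $\omega(\cdot,A,D)$ be the upper regularization of the supremum of all plurisubharmonic functions that are $\le1$ on $D$ and $\le0$ on $A$. The set $A$ is {\it locally pluriregular at $a$} if $\omega(a,A\cap U,U)=0$ for every neighborhood $U$ of $a$. It is {\it locally pluriregular} if this holds at all its points. Given $A_j\subset D_j$, $1\le j\le N$, we put
\begin{align*}
W&=\{z\in D_1\times\dots\times D_N:\ z_j\in A_j\text{ for some }j\},\\
\widehat W&=\Big\{z\in D_1\times\dots\times D_N:\ \sum_j\omega(z_j,A_j,D_j)<1\Big\}.
\end{align*}
A mapping on $W$ is {\it separately holomorphic} if it is holomorphic on each slice $\{z_j=a\}$, $a\in A_j$. For $N=2$ these are the usual cross, envelope and notion of separate holomorphy. For $N>2$ each branch of $W$ has $N-1$ free factors.

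\subsection{Statement of the main results}

\begin{thmA}
Let $M$ be a connected Stein manifold of dimension $N$, let $K\subset M$ be a compact set with connected complement, and let $f:M\setminus K\to Z$ be meromorphic. Then $f$ extends meromorphically to the complement of a finite set. If it does not extend to a point $p$ of this set, then:
\begin{itemize}
\item[1)] $\pi_1(Z)$ has a finite normal subgroup with quotient $\Z$;
\item[2)] $H^0(Z,(T^*Z)^{\otimes q})=0$ for all $q\ge1$;
\item[3)] $Z$ contains a rational curve or is of Hopf type;
\item[4)] the image of a small sphere around $p$ is not homologous to zero;
\item[5)] there are a ball $\B$ around $p$ and a holomorphic correspondence $G:\B\to\Sym^m\B$, whose iterates converge uniformly to $p$, such that $f(x')=f(x)$ for almost every $x\in\B$ and all $x'\in G(x)$.
\end{itemize}
\end{thmA}

\begin{thmB}
Let $D_1,\dots,D_N$ be connected complex manifolds of positive dimension, and let $A_j\subset D_j$ be nonempty and locally pluriregular. Let $f:W\to Z$ be separately holomorphic. Then there are an analytic set $S\subset\widehat W$, empty or of pure codimension $N$, locally pluripolar sets $P_j\subset A_j$, and a meromorphic mapping $\tilde f:\widehat W\setminus S\to Z$ such that:
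\begin{itemize}
\item[$\bullet$] $\tilde f$ is holomorphic near each $z\in\widehat W$ with $z_j\in A_j\setminus P_j$ for some $j$;
\item[$\bullet$] $\tilde f=f$ at each point of $W\cap\widehat W$ where $\tilde f$ is holomorphic.
\end{itemize}
The set $S$ is empty unless $Z$ satisfies 1), 2) and 3) of Theorem A.
\end{thmB}

\begin{corC}
Suppose that $Z$ contains no rational curve. The following are equivalent:
\begin{itemize}
\item[(a)] every $f$ as in Theorem A extends holomorphically to $M$;
\item[(b)] for every $f$ as in Theorem B, $f|_{W\cap\widehat W}$ extends holomorphically to $\widehat W$;
\item[(c)] $Z$ is not of Hopf type.
\end{itemize}
\end{corC}

Indeed, (c) implies (a) and (b) by the two theorems. If $Z$ is of Hopf type, the mapping of Subsection 2.2 violates (a). It also violates (b): for $D_j=\Delta$ and $A_j=\{1/2<|z|<1\}$ one has $\widehat W=\Delta^N$.

\section{Cycles with prescribed boundary}

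\subsection{Boxes and volumes}
\begin{defi}
Let $d=n+k$ with $n\ge1$. A {\rm box} over a domain $V\subset\C^n$ consists of a bounded open set $X\subset\C^d$, a holomorphic map $\pi:X\to V$ whose fibers are empty or $k$-dimensional, and a continuous plurisubharmonic function $\varrho$ such that $(\pi,\varrho):X\to V\times[0,1)$ is proper.
\end{defi}
Write $X_U=\pi^{-1}(U)$ and $X^r=\{\varrho>r\}$. The maximum principle on the fibers shows that, for open $U$ and $r<r'<1$,
\begin{equation}\label{reach}
\text{every component of $X_U$ or of $X_U\cap X^r$ meets $X^{r'}$.}
\end{equation}

In this section $f:X^r\to Z$ is meromorphic, with graph $\Gamma$. We assume that $f$ is {\it regular}. This means that the fibers of $\Gamma\to V$ have dimension at most $k$, and those of $\Gamma\to X^r$ have dimension less than $k$. The fibers $\Gamma_z$, with multiplicities, then form a continuous family of $k$-cycles without compact components.

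Let $\mathcal C$ be the set of pairs $(z,C)$, where $C$ is an effective $k$-cycle in $X\times Z$ that lies over $z$ and equals $\Gamma_z$ in $X^r\times Z$. Cycles carry the topology of currents. Fix a smooth $\chi:X\to[0,1]$, equal to $1$ near $\{\varrho\le r\}$, whose support is proper over $V$. Put
\[
v(C)=\int_C\chi\Omega,\qquad\beta=dd^c|x|^2.
\]

\begin{lem}\label{volume}
The map $(z,v):\mathcal C\to V\times\R$ is continuous and proper. Over a fixed $z$, the function $v$ takes finitely many values below any given bound.
\end{lem}
\begin{proof}
Put $v_j=\int_C\chi\gamma^j\wedge\beta^{k-j}$. For $j<k$, Stokes' formula gives
\[
v_j=\int_C|x|^2dd^c(\chi\gamma^j)\wedge\beta^{k-j-1}\le c\,(v_{j+1}+1),
\]
with $c$ locally uniform in $z$. Indeed, $\pm dd^c\gamma^j\le c\gamma^{j+1}$ on $Z$, and the terms containing derivatives of $\chi$ involve only $\Gamma_z$. Hence $v=v_k$ controls the mass of $C$ on compact sets. Properness follows from Bishop's compactness theorem.

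The noncompact components of $C$ are determined by $z$. The compact ones lie in sets $\{x\}\times Z$. On the Barlet space of compact $k$-cycles of $Z$, the volume $D\mapsto\int_D\Omega$ is continuous and proper. It is pluriharmonic on a desingularization, because $dd^c\Omega=0$. It therefore attains its minimum on each irreducible component and is constant there. By properness, finitely many components lie below a given level.
\end{proof}

The next construction is in the spirit of Varouchas \cite{Va}.

\begin{lem}\label{majorant}
Near each $z_0\in V$ there is a continuous function $b$ with
\[
dd^cb\ge\pi_*\big(\mathbf 1_{\supp d\chi}\,(\beta+\gamma)^{k+1}\wedge[\Gamma]\big).
\]
\end{lem}
\begin{proof}
At a point $y$ of the support $|\Gamma_{z_0}|$, choose generic coordinates $\zeta$, so that every $k$-tuple $\zeta_J$ of them is finite on $|\Gamma_{z_0}|$ at $y$. Let $\chi_J\ge0$ have small support and equal $1$ near $\zeta_J(y)$. Integrate
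\[
|\zeta|^2\chi_J(\zeta_J)(dd^c|\zeta_J|^2)^k
\]
over the part of $\Gamma_z$ near $y$. The result $b_J(z)$ is continuous. Since the factor after $|\zeta|^2$ is closed, $dd^c\sum_Jb_J$ dominates the direct image of $(dd^c|\zeta|^2)^{k+1}\wedge[\Gamma]$ restricted to a neighborhood of $y$. Add finitely many such functions and multiply by a large constant.
\end{proof}

\subsection{A finite-dimensional parameter space}
The following proposition rests on Barlet's change of projection \cite{Ba} and on Douady's compactness argument, as in \cite[Lemma 1.1]{Iv2}.

\begin{prop}\label{param}
Let $(z_0,C_0)\in\mathcal C$ and $r<r_1<1$. There are a finite-dimensional reduced complex space $\mathcal N$ and a continuous injective map $s\mapsto(z(s),C_s)$ on $\mathcal N$ such that:
\begin{itemize}
\item[(i)] $z$ is holomorphic and $\{(s,y):y\in|C_s|\}$ is analytic;
\item[(ii)] the $k$-cycle $C_s$ lies over $z(s)$ and equals $\Gamma_{z(s)}$ in $X^{r_1}\times Z$;
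\item[(iii)] the map has a continuous inverse on a neighborhood of $(z_0,C_0)$ in $\mathcal C$.
\end{itemize}
\end{prop}
\begin{proof}
{\bf Step 1:} {\it Coordinates for cycles.}
A {\it scale} is a chart $(\xi,\eta)\in\C^k\times\C^l$ of $X\times Z$ near a product $\overline P\times\overline Q$ of polydiscs, such that $|C_0|$ misses $\overline P\times\partial Q$. A cycle $C$ near $C_0$ is a branched covering of $P$ of fixed degree. For a holomorphic $k$-form $\phi$, the trace $\Tr_\xi\phi$ is the holomorphic function defined by $\xi_*(\phi\wedge[C])=(\Tr_\xi\phi)\,d\xi$. It depends continuously on $C$.

Choose finitely many scales $P_i^+\times Q_i$, of degrees $m_i$, and polydiscs $P_i^-\Subset P_i\Subset P_i^+$, such that the sets $O_i=P_i^-\times Q_i$ cover $|C_0|\cap\{\varrho\le r_1\}$. Let $\mathbf t(C)$ be the list of the traces on $P_i$ of the forms
\[
\eta^\alpha d\xi_I\wedge d\eta_J,\qquad 0\le\alpha_\mu\le m_i,\quad|I|+|J|=k.
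\]
It belongs to a Banach space $\mathcal B$ of lists of bounded holomorphic functions. The restriction $\mathbf t\mapsto\mathbf t^-$ to the $P_i^-$ is a compact operator.

\smallskip
\noindent{\bf Step 2:} {\it $\mathbf t(C)$ is a holomorphic function of $(z,\mathbf t^-(C))$.}
Call a Banach-valued function of $(z,C)\in\mathcal C$ {\it computable} if, near $(z_0,C_0)$, it equals $\Phi(z,\mathbf t^-(C))$, where $\Phi$ is holomorphic on an open subset of the ambient Banach space. Let $y\in|C_0|$, and let $\xi'$ be a map to $\C^k$ which is finite on $|C_0|$ at $y$. The {\it local trace} of $\phi$ at $y$ is $\Tr_{\xi'}\phi$ taken over the part of $C$ near $y$, viewed as a bounded function near $\xi'(y)$. By Cauchy's formula and a partition of unity on the distinguished boundary of $P_i^+$, it suffices to show that all local traces are computable.

If $\varrho(y)>r$, the local trace is holomorphic in $z$. So let $y\in O_i$, with coordinates $(\xi,\eta)$.

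(a) {\it The case $\xi'=\xi$.} Let $F_\mu(\xi,\cdot)$ be the monic polynomial whose roots are the $m_i$ values of $\eta_\mu$ on $C$. Its coefficients are polynomials in $\mathbf t^-$. Take a small polydisc $Q^*$ around $\eta(y)$, with distinguished boundary $\partial_0Q^*$. For $g$ holomorphic near $y$, put
\[
R_g(\xi,\eta)=\frac1{(2\pi i)^l}\int_{\partial_0Q^*}g(\xi,\zeta)\prod_\mu\frac{F_\mu(\xi,\zeta_\mu)-F_\mu(\xi,\eta_\mu)}{F_\mu(\xi,\zeta_\mu)(\zeta_\mu-\eta_\mu)}\,d\zeta .
\]
This is a polynomial of degree less than $m_i$ in each $\eta_\mu$. Its coefficients are holomorphic in $\mathbf t^-$ and are bounded linear functions of $g$. On $|C|$ it equals $g$ where $\eta\in Q^*$, and $0$ elsewhere. So the local trace of $g\,d\xi_I\wedge d\eta_J$ is the full trace of $R_g\,d\xi_I\wedge d\eta_J$, which is computable. The same holds for bounded families of forms.

(b) {\it The case where $|C_0|$ is smooth at $y$ and both $\xi,\xi'$ are coordinates on it.} After composing $\xi$ with a local biholomorphism, we have $\xi'=\xi+h$ with $h=0$ on $|C_0|$, and $\xi(y)=0$. Fix a small $\delta$. For $C$ near $C_0$ we have $|h|<\delta/4$ on the relevant part of $C$.

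The function $T_\phi(t,a)=\Tr_{\xi+th}\phi\,(a)$ is holomorphic for $|t|<2$, $|a_j|<2\delta$, being a trace on $\{|t|<2\}\times C$. Pairing it with a test function of $a$ and differentiating, we get $\partial_tT_\phi=-\sum_j\partial_{a_j}T_{h_j\phi}$. The formulas of Taylor and Cauchy give, for $|a_j|<\delta/2$,
\begin{align*}
\Tr_{\xi'}\phi\,(a)&=\sum_\nu\frac{(-1)^{|\nu|}}{\nu!}\,\partial^\nu\Tr_\xi(h^\nu\phi)(a)\\
&=\frac1{(2\pi i)^k}\int_{|\xi_j|=\delta}\Tr_\xi\Big(\frac{\phi}{\prod_j(\xi'_j-a_j)}\Big)\,d\xi .
\end{align*}
The last form is holomorphic and bounded near the part of $|C_0|$ above the torus, uniformly in $a$. By (a) and a partition of unity, the integral is computable.

(c) {\it The general case.} The points of $|C_0|$ near $y$ where (b) does not apply are sent by $\xi'$ into a hypersurface. In suitable linear coordinates, some small polydisc centered at $\xi'(y)$ has its distinguished boundary disjoint from this hypersurface. Cauchy's formula reduces the claim to (b).

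\smallskip
\noindent{\bf Step 3:} {\it Construction of $\mathcal N$.}
By Step 2, the points $(z,\mathbf t(C))$ satisfy an equation $\mathbf t=\Phi(z,\mathbf t^-)$. Its linearization in $\mathbf t$ is Fredholm. By the implicit function theorem, the solutions near $(z_0,\mathbf t(C_0))$ lie in a finite-dimensional submanifold of $V\times\mathcal B$.

In this submanifold, require that the power sums listed in $\mathbf t$ take their values in $\Sym^{m_i}\C^l$. We obtain an analytic set $\mathcal N_0$ and, for each $i$, a continuous family of cycles $C_i(s)$ in $P_i\times Q_i$ with analytic total support. Traces of these cycles in any smaller scale are continuous in $s$ and holomorphic on the regular part of $\mathcal N_0$. Such functions have analytic zero sets. Hence the following conditions define an analytic subset $\mathcal N\subset\mathcal N_0$ near the base point:
\begin{itemize}
\item $C_i(s)$ lies over $z(s)$, and its traces are the entries of $\mathbf t$;
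\item $C_i(s)=C_j(s)$ in finitely many small scales covering $|C_0|\cap\overline O_i\cap\overline O_j$;
\item $C_i(s)=\Gamma_{z(s)}$ in finitely many small scales covering $|C_0|\cap\overline O_i\cap\{\varrho\ge r_1\}$.
\end{itemize}
All supports stay close to $|C_0|$ on compact sets. So the cycles $C_i(s)|_{O_i}$ and $\Gamma_{z(s)}|_{X^{r_1}\times Z}$ glue to a closed cycle $C_s$, which determines $\mathbf t$. The inverse in (iii) is $(z,C)\mapsto(z,\mathbf t(C))$.
\end{proof}

\section{Preparatory extension results}

Keep the setting of Section 3. Let $U$ be the largest open subset of $V$ such that $f$ extends meromorphically to $X^r\cup X_U$. Put $E=V\setminus U$ and
\[
a=\pi_*(\chi f^*\Omega)\ \text{ on }U,\qquad\theta=\pi_*\big(dd^c(\chi\Omega)\wedge[\Gamma]\big)\ \text{ on }V.
\]
The closed current $\theta$ is defined on all of $V$, because $dd^c(\chi\Omega)$ is supported over $\supp d\chi$. On $U$ we have $dd^ca=\theta$.

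On a small ball write $\theta=dd^cb_0$. By Lemma \ref{majorant}, both $cb+b_0$ and $cb-b_0$ are plurisubharmonic for large $c$. Their sum is continuous, so $b_0$ is continuous. In this ball, the function
\begin{equation}\label{defu}
u=b_0-a
\end{equation}
is pluriharmonic on $U$. We set $u=-\infty$ on $E$.

\begin{prop}\label{polar}
If $U\ne\varnothing$, then each such $u$ is plurisubharmonic and not identically $-\infty$.
\end{prop}
\begin{proof}
Let $\Gamma'$ be the extended graph over $U$. The points where it is not regular lie in $\{\varrho\le r\}$. By a dimension count they project to a nowhere dense analytic subset of $U$. Over its complement $U_0$, the cycles $\Gamma'_z$ depend continuously on $z$ and have no compact components, and $a(z)=v(\Gamma'_z)$.

We claim that
\begin{equation}\label{claim}
z_0\in V,\quad\liminf_{U_0\ni z\to z_0}a(z)<\infty\qquad\Longrightarrow\qquad z_0\in U.
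\end{equation}
Granting this, $u$ tends to $-\infty$ at $\partial U$. So $u$ is plurisubharmonic or identically $-\infty$ on its ball. The connectedness of $V$ excludes the second case.

To prove \eqref{claim}, use Lemma \ref{volume} to choose $c$ larger than the lower limit and a ball $V'$ around $z_0$ over which $v$ omits the value $c$. The set $U'=\{z\in U_0\cap V':a(z)<c\}$ is open and nonempty. Let $\mathcal P_0=\{(z,\Gamma'_z):z\in U'\}$, and let $\mathcal P$ be its closure in $\mathcal C|_{V'}$. Then $\mathcal P$ is proper over $V'$, and its part over $U_0$ is $\mathcal P_0$.

Apply Proposition \ref{param} at a point of $\mathcal P$. Near a point of $\mathcal P_0$ in $\mathcal N$ we have $C_s=\Gamma'_{z(s)}+D_s$, where $D_s$ is a compact effective cycle of small volume. Thus $D_s=0$, and $z$ is injective there.

Let $\mathcal N^*$ be the union of the irreducible components of $\mathcal N$ that meet $\mathcal P_0$. It contains $\mathcal P$ locally. By the injectivity just proved, $z:\mathcal N^*\to V$ is locally biholomorphic outside an analytic set of dimension less than $n$. Near a point $s$ where it is so, the supports $|C_s|$ form an analytic set which extends $\Gamma|_{X^{r_1}}$ over a neighborhood of $z(s)$. By \eqref{reach}, its dominant components form a meromorphic graph extending $f$. Hence $z(s)\in U$.

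It follows that $\mathcal P\setminus\mathcal P_0$ is covered by countably many analytic families of dimension less than $n$. In particular $\partial U'\cap V'$ is thin, so $U'$ is dense in $V'$. Moreover, the closure of $\Gamma'|_{U'}$ in $X_{V'}\times Z$ adds only a closed set of Hausdorff dimension at most $2(n-1+k)=2d-2$.

By Shiffman's theorem \cite{Sh1}, a closed set of zero $(2d-1)$-dimensional measure is removable for analytic sets of pure dimension $d$. So this closure is a meromorphic graph, and $V'\subset U$.
\end{proof}

To remove the regularity assumption we vary the projection. For a linear map $\lambda:\C^d\to\C^n$ put $\pi_\lambda(x)=\pi(x)+\lambda x$. Given an almost meromorphic $f$, call $(x,\lambda)$ {\it bad} if $x\in S(f)$, or if regularity for $\pi_\lambda$ fails at some point of the graph above $x$. This is a closed condition.

\begin{lem}\label{generic}
The pairs $(\pi_\lambda(x),\lambda)$ with $(x,\lambda)$ bad form a set of Hausdorff codimension at least $2$. For each $p$ and almost every $\lambda$, there is no bad $(x,\lambda)$ with $x\ne p$ and $\pi_\lambda(x)=\pi_\lambda(p)$.
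\end{lem}
\begin{proof}
The union $S'$ of $S(f)$ and of the set where the graph has fibers of dimension $\ge k$ has Hausdorff dimension at most $2n-2$. The fibers of $(\pi_\lambda,\lambda)$ on the graph of $f$ have dimension $>k$ only over a countable union of submanifolds of positive codimension. This gives the first assertion.

For $x\ne p$, the equation $\pi_\lambda(x)=\pi_\lambda(p)$ imposes $n$ independent affine conditions on $\lambda$. So for almost every $\lambda$ it has no solution in $S'\setminus\{p\}$, and its solutions in the graph, away from $p$, form a set of dimension at most $k$.
\end{proof}

\begin{prop}\label{box}
Let $X$ be a box over $V$ and let $V_0\subset V$ be a nonempty open set. Every almost meromorphic mapping $f:X^r\cup X_{V_0}\to Z$ has an almost meromorphic extension to $X$. The set $X_{V_0}$ is allowed to be empty.
\end{prop}
\begin{proof}
Fix domains $V''\Subset V'\Subset V$ meeting $V_0$, and numbers $r<r_0<r'<1$. If $\Lambda$ is a small ball of linear maps, then
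\[
\widetilde X=\{(x,\lambda)\in X\times\Lambda:\ \pi_\lambda(x)\in V',\ \varrho(x)<r'\}
\]
is a box over $V'\times\Lambda$, with projection $(\pi_\lambda,\lambda)$ and function $\varrho/r'$. It contains $X'\times\Lambda$, where $X'=X_{V''}\cap\{\varrho<r'\}$.

Let $T\subset V'\times\Lambda$ be the image of the bad pairs with $r_0\le\varrho\le r'$. It is thin. Over its complement, $F(x,\lambda)=f(x)$ is regular on $\{\varrho>r_0\}$. Almost every fiber of $\pi$ over $V_0$ misses $S(f)$, so $F$ extends over some open set. By Proposition \ref{polar}, $F$ extends meromorphically over the complement of $T\cup E$, with $E$ locally pluripolar.

By \eqref{reach} the extension is locally independent of $\lambda$. For almost every $x\in X'$, the set of $\lambda$ such that $F$ is holomorphic at $(x,\lambda)$ has thin complement, so it is connected. Thus $F$ defines a single-valued meromorphic mapping on
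\[
O=\{x\in X':\ (\pi_\lambda(x),\lambda)\notin T\cup E\text{ for some }\lambda\}.
\]
The complement of $O$ in $X'$ is thin. By \eqref{reach} this mapping agrees with $f$.

It remains to show that $S_1=\{x\in X'\setminus O:\varrho(x)\le r\}$ has dimension at most $2n-2$. We use Marstrand's projection argument \cite{Ma}. Let $p\in S_1$. By Lemma \ref{generic} there are a neighborhood $O_p$ of $p$ and a ball $\Lambda'\subset\Lambda$ such that $O_p\times\Lambda'$ is projected into a small polydisc disjoint from $T$. Then $\pi_\lambda(S_1\cap O_p)$ is pluripolar for almost every $\lambda\in\Lambda'$.

If $S_1\cap O_p$ had dimension larger than $2n-2$, it would carry a nonzero measure of finite $t$-energy with $2n-2<t<2n$. But
\[
\int_{\Lambda'}|\pi_\lambda(x)-\pi_\lambda(x')|^{-t}d\lambda\le c\,|x-x'|^{-t}.
\]
So almost every projection of this measure would have finite $t$-energy, which is impossible on a pluripolar set. Finally, let $V''$ exhaust $V$.
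\end{proof}

\section{The singular set}

\subsection{Periods}
Let $f$ be almost meromorphic near a point $p\in S:=S(f)$ of $\C^d$. By Lemma \ref{generic}, for almost every linear projection $\pi$ there are arbitrarily small products of balls $X=V\times B$ centered at $p$, in linear coordinates $(z,w)$ with $z=\pi$, such that $f$ is regular on $X^{1/2}$. Here $B$ is rescaled to the unit ball and $\varrho=|w|$. We call $X$ a {\it standard box}.

We have $E=\pi(S\cap X)$. We take $V$ so small that $b$ and $u$ are defined on $V$, and we take $\chi=\chi(|w|)$.

\begin{lem}\label{period}
Let $\sigma$ be a smooth $2$-chain in $V$ with boundary in $V\setminus E$. If $1/2<t<1$ and $B_t=\{|w|<t\}$, then
\[
\int_{\partial\sigma}d^cu=-\big\langle[d^c\Omega],f_*\partial(\sigma\times B_t)\big\rangle .
\]
\end{lem}
\begin{proof}
Put $T=f^*\Omega$. The left side equals $\int_\sigma\theta-\int_{\partial\sigma}d^ca$. After a convolution we may compute as if $T$ were smooth. In $d^c(\chi T)=d^c\chi\wedge T+\chi d^cT$, the first term is supported in $X^{1/2}$, and its two contributions cancel by Stokes' formula. What remains is
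\[
\int_{\sigma\times B}d\chi\wedge d^cT-\int_{\partial\sigma\times B}\chi d^cT=\int\chi'(t)\Big(\int_{\partial(\sigma\times B_t)}d^cT\Big)dt .
\]
The inner integral does not depend on $t$, and $\int\chi'=-1$.
\end{proof}

\subsection{A weight on the abelian covering}
Let $\hZ\to Z$ be the covering with group $H_1(Z,\Z)/\text{torsion}\simeq\Z^{b_1}$. Forms on $Z$ are identified with their lifts. The next lemma is a perturbation of a principal eigenfunction. Twisted Gauduchon forms of this kind have been used on surfaces for other purposes \cite{AD}.

\begin{lem}\label{weight}
If $[d^c\Omega]\ne0$ in $H^{2N-1}(Z,\R)$, there are $\varepsilon>0$ and a smooth $\varphi:\hZ\to\R$ such that $d\varphi$ descends to a nonexact form on $Z$ and
\[
dd^c(e^\varphi\Omega)\le-\varepsilon e^\varphi\gamma^N .
\]
\end{lem}
\begin{proof}
By Poincar\'e duality there is a closed real $1$-form $\alpha$ with $\int_Z\alpha\wedge d^c\Omega=-\int_Z\gamma^N$. Let $\varphi_0$ be a primitive of $\alpha$ on $\hZ$. The form
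\[
dd^c(\varphi_0\Omega)=d(d^c\varphi_0\wedge\Omega)+\alpha\wedge d^c\Omega
\]
descends to $Z$ and has the same integral as $-\gamma^N$.

The operator $g\mapsto dd^c(g\Omega)$ is elliptic. Its adjoint $g\mapsto dd^cg\wedge\Omega$ kills only constants, by the maximum principle. After adding a function on $Z$ to $\varphi_0$, we therefore have $dd^c(\varphi_0\Omega)=-\gamma^N$. Then
\[
dd^c(e^{t\varphi_0}\Omega)=e^{t\varphi_0}\big(-t\gamma^N+t^2d\varphi_0\wedge d^c\varphi_0\wedge\Omega\big).
\]
Take $\varphi=t\varphi_0$ with $t>0$ small.
\end{proof}

If $b_1\ge2$, then $\hZ$ has one end. If $b_1=1$, it has an {\it upper end}, where $\varphi\to+\infty$, and a {\it lower end}, where $\varphi\to-\infty$.

\subsection{Counting preimages}
Now let $d=N$, so that $V$ is a disc. Since $E$ is polar, we may shrink $V$ so that its boundary misses $E$. Then $S\cap X$ is compact, and $\mu:=\int_Vdd^cu$ is finite and positive. By Lemma \ref{period}, $[d^c\Omega]\ne0$, so Lemma \ref{weight} applies.

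Let $X^*\subset X$ be the set where $f$ is holomorphic. Its complement has real codimension at least $4$, so $X^*$ is simply connected. Hence $f$ lifts to a meromorphic mapping $\hf:X\setminus S\to\hZ$. Preimages under $\hf$ will be taken in $X^*$.

\begin{prop}\label{count}
We have $b_1(Z)=1$. Moreover, there are a compact neighborhood $X_1\subset X$ of $S\cap X$, an integer $m\ge1$ and a number $c$ with the following properties. The mapping $\hf$ has generic rank $N$, and $\varphi\circ\hf$ is bounded above near $S\cap X$. On the unbounded component $\hZ_-$ of $\{\varphi<c\}$ there is a holomorphic map
\[
\Psi:\hZ_-\to\Sym^m\C^N
\]
such that $\Psi(y)=\hf^{-1}(y)\cap X_1$ for almost every $y$.
\end{prop}
\begin{proof}
Choose a smooth $\psi:X\to[0,1]$ with compact support in $\{\chi=1\}$, equal to $1$ near $S\cap X$. Put $X_1=\{\psi=1\}$. By Lemma \ref{period},
\begin{equation}\label{flux}
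\int_Xd\psi\wedge f^*d^c\Omega=\mu>0 .
\end{equation}

\noindent{\bf Step 1:} {\it The weighted volume is finite.}
Put $a'=\pi_*(\chi\hf^*(e^\varphi\Omega))\ge0$. The function $\varphi\circ\hf$ is bounded over $\supp d\chi$. By Lemmas \ref{majorant} and \ref{weight}, for a large constant $c'$,
\[
dd^c(c'b-a')\ge\varepsilon\,\pi_*\big(\chi\hf^*(e^\varphi\gamma^N)\big)\qquad\text{on }V\setminus E.
\]
So $c'b-a'$ is subharmonic and bounded above. It extends across the polar set $E$, and its Riesz mass is locally finite. Therefore
\begin{equation}\label{finite}
\int_{X^*}\psi\,\hf^*(e^\varphi\gamma^N)<\infty .
\end{equation}
For a polynomial $g$ on $\C^N$, it follows that
\[
F_g(y)=\sum_{\hf(x)=y}\psi(x)g(x)
\]
is defined almost everywhere and is locally integrable on $\hZ$. As a current, $F_g=\hf_*(\psi g)$.

\smallskip
\noindent{\bf Step 2:} {\it The singular set creates no boundary.} We claim that
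\begin{equation}\label{stokes}
dF_1=\hf_*(d\psi),\qquad\bar\partial F_g=\hf_*(g\,\bar\partial\psi).
\end{equation}
Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\kappa_j=\kappa(-u/j)$. Then $\kappa_j\psi$ is smooth with compact support in $X\setminus S$, so $\hf_*$ commutes with $d$ and $\bar\partial$ on $\kappa_j\psi g$. It suffices to show that $\int\psi\,|d\kappa_j\wedge\hf^*\alpha|\to0$ for every test form $\alpha$ of degree $2N-1$ on $\hZ$.

By the Cauchy--Schwarz inequality, the square of this integral is at most a constant times
\[
\Big(\int_Va\,d\kappa_j\wedge d^c\kappa_j\Big)\Big(\int_{\{u\le-j\}}\psi\,\hf^*(\mathbf 1_{\supp\alpha}\gamma^N)\Big).
\]
The second factor tends to $0$ by \eqref{finite}. On $\supp d\kappa_j$ we have $a=O(j)$ by \eqref{defu}. Since $u$ is harmonic outside $E$, for large $j$ we also have
\[
\int_{\{-2j<u<-j\}}du\wedge d^cu=j\mu .
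\]
So the first factor is bounded, and \eqref{stokes} follows.

\smallskip
\noindent{\bf Step 3:} {\it The ends.}
Let $L\subset\hZ$ be a compact set containing the image of the closure of $\{0<\psi<1\}$. Outside $L$, the function $F_1$ counts the preimages in $X_1$. By \eqref{stokes} it is locally constant there.

It cannot have compact support. Otherwise \eqref{flux} and \eqref{stokes} would give
\[
\mu=\int dF_1\wedge d^c\Omega=-\int F_1\,dd^c\Omega=0.
\]
In particular $\hf$ has generic rank $N$.

On the other hand, $\int F_1e^\varphi\gamma^N<\infty$ by \eqref{finite}. But $\int_{\hZ}e^\varphi\gamma^N=\infty$, because a positive character of $\Z^{b_1}$ is not summable. If $\hZ$ had one end, $F_1$ would be constant near infinity and hence zero there. Thus $b_1=1$.

For the same reason $F_1$ vanishes near the upper end. Since $\hf$ is open on a dense open set, $\varphi\circ\hf$ is bounded above in the interior of $X_1$. Near the lower end, $F_1$ is an integer $m\ge1$. Choose $c<\min_L\varphi$. On $\hZ_-$ the $F_g$ are holomorphic, and for monomials $g$ they are almost everywhere the power sums of the $m$ preimages. They define $\Psi$.
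\end{proof}

\subsection{Analyticity}
\begin{thm}\label{analytic}
The singular set $S$ of an almost meromorphic mapping into $Z$ is empty or analytic of pure codimension $N$. In the second case, some meromorphic mapping of a punctured ball of $\C^N$ into $Z$ does not extend to the center.
\end{thm}
\begin{proof}
Take a standard box at $p\in S$. Since $dd^cu\ne0$, there is a set of parallel lines $\ell\subset V$ of positive measure on which $u$ is neither harmonic nor identically $-\infty$. For almost every such line, $f|_{\ell\times B}$ is almost meromorphic, and its volume function is $a|_\ell$. This function is not locally bounded, so $f|_{\ell\times B}$ has a singular point. Proposition \ref{count} gives $b_1(Z)=1$.

Hence $H_{2N-1}(Z,\Z)\simeq H^1(Z,\Z)\simeq\Z$. By Lemma \ref{period}, the periods of $d^cu$ in $V\setminus E$ lie in $\mu_0\Z$ for some $\mu_0>0$. Thus $e^{u/\mu_0}=|g|$ with $g$ holomorphic on $V\setminus E$. By Rad\'o's theorem $g$ extends holomorphically by zero. So in every standard box, $\pi(S\cap X)$ is a hypersurface of $V$.

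Let $S'$ be the smallest analytic germ at $p$ containing $S$. Almost every linear projection to $\C^n$ sends $S'$ into a hypersurface, so $\dim S'\le n-1$. Let $q\in S$ be a regular point of a small representative of $S'$. Take a small standard box at $q$ whose projection embeds $S'$. Since the image of $S$ is a hypersurface, $S=S'$ near $q$ and $\dim_qS'=n-1$.

So $S$ is open and closed in the regular part of $S'$. By minimality it meets every component of this regular part. Hence $S=S'$ near $p$. The last assertion follows by applying the first to $f|_{\ell\times B}$.
\end{proof}

\section{The proof of Theorem A}

\subsection{The extension}
Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $M$ and put $M_c=\{\rho>c\}$. No component of $M_c$ is relatively compact. So $f$, given near infinity, has at most one almost meromorphic extension to $M_c$. Suppose that the infimum $c$ of the levels for which an extension exists is finite. Then $f$ extends to $M_c$.

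Let $\rho(p)=c$. In coordinates centered at $p$, a small perturbation $g$ of the Levi polynomial is nonconstant and satisfies $g(0)=0$ and
\[
\rho-c\ge\operatorname{Re}g+\varepsilon|x|^2\qquad(|x|<\delta).
\]
The set $X=\{|x|<\delta,\ |g|<\varepsilon\delta^2/4\}$ is a box with $\pi=g$ and $\varrho=|x|/\delta$. Both $X^{1/2}$ and $X\cap\{\operatorname{Re}g>0\}$ lie in $M_c$. Proposition \ref{box} gives an extension to $X$. By the maximum principle for $\rho$ on the fibers, every component of $X\cap M_c$ meets $X^{1/2}$. So the extension agrees with $f$ on all of $X\cap M_c$.

Fix a Riemannian metric, choose a ball around each such $p$ inside its box, and divide its radius by three. If two of the reduced balls meet, the smaller one lies in both boxes and meets $M_c$. Hence the local extensions glue, and $f$ extends to some $M_{c'}$ with $c'<c$. This is a contradiction.

So there is an almost meromorphic extension to $M$. It agrees with $f$ on the connected set $M\setminus K$. Its singular set is discrete by Theorem \ref{analytic} and lies in $K$, so it is finite.

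\subsection{Proof of 1), 2), 4) and 5)}
Let $p=0$ be a singular point, and take a standard box containing no other one. Assertion 4) follows from \eqref{flux}. We use the notation of Proposition \ref{count}. Let $\tau$ be the generator of the deck group that decreases $\varphi$. Then $\tau\hZ_-\subset\hZ_-$ and $\hZ=\bigcup_j\tau^{-j}\hZ_-$.

The image under $\hf$ of a compact subset of $X_1\setminus\{0\}$ is relatively compact. Hence
\begin{equation}\label{limit}
\Psi(y)\longrightarrow m\cdot[0]\qquad\text{at the lower end.}
\end{equation}
The analytic set $\mathcal G=\{(x,y):x\in\Psi(y)\}$ is a branched covering of $\hZ_-$ of degree $m$. It lies in the closure of the graph of $\hf$, and its projection to $\C^N$ has generic rank $N$ on each component.

\smallskip
\noindent{\it Proof of 1).}
Remove from $\hZ_-$ the branch locus and the image of $\mathcal G\cap\{x\notin X^*\}$. Their union is thin. Over its complement, $\mathcal G$ is an unramified covering of degree $m$, and its projection to $\hZ$ factors through the simply connected set $X^*$. So the image of $\pi_1(\hZ_-)$ in $\pi_1(\hZ)$ has at most $m$ elements. The same holds for each $\tau^{-j}\hZ_-$. These sets increase to $\hZ$, so $\pi_1(\hZ)$ has at most $m$ elements.

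\smallskip
\noindent{\it Proof of 2).}
Let $s$ be a holomorphic section of $(T^*Z)^{\otimes q}$. By the classical Hartogs theorem, $f^*s$ extends holomorphically to $X$. The local branches $x^{(i)}$ of $\Psi$ satisfy $s=(x^{(i)})^*f^*s$. The function $h=\sum_i|x^{(i)}|^2$ is continuous and plurisubharmonic, and we get
\[
|s|^{2/q}\gamma^N\le c\,dd^ch\wedge\Omega\qquad\text{on }\hZ_- .
\]
Since $s$ and $\gamma$ are $\tau$-invariant, every test function $\zeta\ge0$ on $\hZ_-$ satisfies
\[
\int\zeta|s|^{2/q}\gamma^N\le c\int(h\circ\tau^j)\,dd^c(\zeta\Omega).
\]
The right side tends to $0$ by \eqref{limit}. Hence $s=0$.

\smallskip
\noindent{\it Proof of 5).}
Take a small ball $\B\subset X_1$ around $0$. Since $\varphi\circ\hf$ is bounded above on $\B$, we can fix $j_0\ge1$ so large that the closure of $\tau^{j_0}\hf(\B\cap X^*)$ lies in $\hZ_-$, and $\Psi$ takes values in $\Sym^m(\frac12\B)$ on it. The bounded map
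\begin{equation}\label{defG}
G=\Psi\circ\tau^{j_0}\circ\hf
\end{equation}
extends holomorphically to $\B$. For almost every $x$, each $x'\in G(x)$ satisfies $\hf(x')=\tau^{j_0}\hf(x)$. So $f(x')=f(x)$. Moreover, the $\nu$-th iterate of $G$ at $x$ has the same support as $\Psi(\tau^{\nu j_0}\hf(x))$. By \eqref{limit} and continuity, the iterates converge uniformly to $0$.

\subsection{Proof of 3)}
Assume that $Z$ contains no rational curve. Then $\hf$ is holomorphic on $\B\setminus\{0\}$. Let $\Gamma\subset\B\times\hZ$ be the closure of its graph.

The graph lies in the analytic set $\{G(x)=\Psi(\tau^{j_0}y)\}$. This set has dimension $N$ at a generic point of the graph, because $\Psi$ has generic rank $N$. So $\Gamma$ is one of its irreducible components. In particular the cluster set
\[
Q=\{y\in\hZ:\ (0,y)\in\Gamma\}
\]
is analytic in $\hZ$. The function $\varphi$ is bounded above on $Q$. We identify $m\cdot[0]$ with the origin of the space of power sums; then $\Psi^{-1}(0)\subset Q$. In the first three steps we assume $Q\ne\varnothing$ and reach a contradiction.

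\smallskip
\noindent{\bf Step 1:} {\it There are a domain $R\subset\P^1$ and a nonconstant proper holomorphic map $\nu:R\to Q$.}

The set $Q$ has no isolated point. Indeed, at such a point the projection $\Gamma\to\B$ would be finite, hence open. Then $\hf$ would send a punctured neighborhood of $0$ into a coordinate ball and would extend.

So we can choose two arcs $c_1,c_2:(\Delta,0)\to(\B,0)$, vanishing only at $0$, along which $\hf$ has two different limits in $Q$. For generic $e\in\C^N$, the map
\[
\sigma(s,t)=c_1(s)+c_2(t)+st\,e
\]
has an isolated zero at the origin. The closure of the graph of $\hf\circ\sigma$ is an irreducible component of $\{(\sigma(s,t),y)\in\Gamma\}$. Its fiber over the origin has at least two points. By the preceding argument this fiber has no isolated point.

Hence a desingularization $\Sigma$ of this surface contains an irreducible curve over the origin whose normalization $R$ maps properly and nonconstantly to $Q$. The map $\Sigma\to\C^2$ is injective outside the fiber over the origin.

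As long as $R$ is contracted by this map, blow up its image and lift the map near the generic point of $R$. Each step lowers the vanishing order of the Jacobian along $R$. After finitely many steps, $R$ maps nonconstantly to an exceptional curve $\P^1$. The lifted map is open near generic points of $R$ and is generically injective. So $R\to\P^1$ is injective.

\smallskip
\noindent{\bf Step 2:} {\it $R$ has a puncture.}

There are no rational curves, so $R\ne\P^1$. As $\nu$ is proper and $\varphi\circ\nu$ is bounded above, $\nu$ tends to the lower end at $\partial R$. For $j\ll0$ the curve $\tau^j\nu(R)$ is not contained in $Q$. Therefore
\begin{equation}\label{nonzero}
\Psi\circ\tau^j\circ\nu\ \text{ has only isolated zeros for }j\ll0 .
\end{equation}
This map is defined outside a compact subset of $R$, and it tends to $0$ at $\partial R$. By Rad\'o's theorem its extension by zero to $\P^1\setminus R$ is holomorphic. So every point of $\partial R$ is isolated in $\P^1\setminus R$. Let $t$ be a coordinate centered at such a point.

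\smallskip
\noindent{\bf Step 3:} {\it A contradiction by linear algebra.}

Let $\mathcal R$ be the space of holomorphic functions on $\tau^{-j_0}\hZ_-$ that tend to $0$ at the lower end. Put $TF=F\circ\tau$. Fix $\ell\ge1$. For $j\in\Z$, the function $F\circ\tau^j\circ\nu$ extends holomorphically across $t=0$. Let $e_j(F)$ be its $\ell$-jet there. Then
\[
e_{j+1}=e_j\circ T .
\]
Since $Q\subset\tau^{-j_0}\hZ_-$, the function $F\circ\nu$ is defined on all of $R$. It tends to $0$ at $\partial R$, so it vanishes. Thus $e_0=0$.

The subspace $\mathcal R'=\bigcap_j\ker e_j$ is $T$-invariant. We show that it has finite codimension. The function $F\circ\hf$ extends holomorphically to $0$. If it vanishes there to order $m(\ell+1)$, then near the lower end
\[
|F(y)|\le c\max_{x\in\Psi(y)}|x|^{m(\ell+1)} .
\]
The points of $\Psi(\tau^j\nu(t))$ are $O(|t|^{1/m})$, because their power sums vanish at $t=0$. So $F\in\mathcal R'$, as required.

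On the finite-dimensional space $\mathcal R/\mathcal R'$, the images of $T^i$ coincide for all $i\ge i_0$. Let $j\le0$. Since $e_{j-i_0}\circ T^{i_0-j}=e_0=0$, the map $e_{j-i_0}$ vanishes on the image of $T^{i_0}$. Hence $e_j=0$.

As $\ell$ is arbitrary, $F\circ\tau^j\circ\nu$ vanishes near the puncture for all $F\in\mathcal R$ and $j\le0$. Taking for $F$ the components of $\Psi\circ\tau^{j_0}$, we contradict \eqref{nonzero}. Thus $Q=\varnothing$.

\smallskip
\noindent{\bf Step 4:} {\it Filling the lower end.}

Since $Q$ is empty, $\hf(x)$ tends to the lower end as $x\to0$. Near that end, every $x\in\Psi(y)$ is nonzero and satisfies $\hf(x)=y$. With \eqref{limit}, it follows that $\Psi$ maps a neighborhood of the end injectively and properly into a small punctured ball of the space of power sums.

By the Remmert--Stein theorem, the closure of the image is analytic. Its normalization adds exactly one point $o$ to this neighborhood, since there is only one end. So $Y=\hZ\cup\{o\}$ is a normal complex space.

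The maps $\tau^{\pm1}$ and $\hf$ extend continuously, hence holomorphically, with $\tau(o)=o$ and $\hf^{-1}(o)=\{0\}$. The iterates of $\tau$ converge locally uniformly to $o$. Therefore $Z$ is of Hopf type, and Theorem A is proved. \hfill$\square$

\section{Holomorphic discs and the proof of Theorem B}

\subsection{Open crosses}
We follow the method of discs of \cite{Ng}. We use this consequence of Rosay's theorem \cite{Ro}, stated in \cite[Lemma 3.2 and Proposition 3.4]{Ng}. Let $A$ be a nonempty open subset of a manifold $D$, let $p\in D$ and $\varepsilon>0$. Then there are a neighborhood $U$ of $p$, an open set $T\subset\C$ and a holomorphic map $\Phi:U\times\Delta\to D$ such that $\Phi(z,0)=z$, $\Phi(U\times(T\cap\Delta))\subset A$, and $\partial\Delta\setminus T$ has normalized length less than $\omega(p,A,D)+\varepsilon$.

\begin{prop}\label{open}
If the $A_j$ are open and $f:W\to Z$ is holomorphic, then $f$ has an almost meromorphic extension to $W\cup\widehat W$.
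\end{prop}
\begin{proof}
Let $p\in\widehat W$. A {\it system} at $p$ consists, for each $j$, of the following data:
\begin{itemize}
\item a coordinate ball $U_j\ni p_j$ and a holomorphic map $\Phi_j:U_j\times\Delta\to D_j$ with $\Phi_j(z,0)=z$;
\item a nonconstant continuous $h_j:\overline\Delta\to[0,1]$, harmonic in $\Delta$.
\end{itemize}
We require that $\Phi_j(U_j\times\{t\})\subset A_j$ for all $t\in\Delta$ near the closure of $\{h_j<1\}\cap\partial\Delta$, and that $\sum h_j(0)<1$. Systems exist by the result just quoted.

Put $U=\prod U_j$ and $\Phi=\prod\Phi_j$. Let $H$ be holomorphic on $\Delta^N$ with real part $\sum h_j(t_j)$. For small $\delta>0$, the set $U\times\{\operatorname{Re}H<1-\delta\}$ is a box over $U\times\{\operatorname{Re}\zeta<1-\delta\}$, with $\pi=(z,H)$ and $\varrho=\max|t_j|$. The map $f\circ\Phi$ is defined where $\varrho$ is close to $1$, and the fibers over $\operatorname{Re}\zeta<0$ are empty. Apply Proposition \ref{box} and let $\delta\to0$. We obtain an almost meromorphic $F$ on $U\times\{\operatorname{Re}H<1\}$, equal to $f\circ\Phi$ near the points where $\sum h_j<1$ and some $|t_j|=1$.

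By the identity principle, $dF$ annihilates $\ker d\Phi_j$ wherever $F$ is holomorphic and $\Phi_j$ is a submersion. In particular $F$ factors locally through $\Phi_j$ near $t_j=0$. So its restrictions to $t_j=0$ and to $t=0$ are almost meromorphic. We define $\tilde f=F(\cdot,0)$ near $p$.

Suppose that two systems differ only in the index $1$. The restrictions of the two maps $F$ to $t_1=0$ are both defined where
\[
\sum_{j\ge2}h_j(t_j)<1-\max(h_1(0),h_1'(0)).
\]
By the minimum principle, each component of this set reaches a point where $|t_2|=1$ and the inequality is still strict. Near such a point both restrictions equal $f(z_1,\Phi_2,\dots,\Phi_N)$. So they coincide, and $\tilde f$ is the same for the two systems.

Any two systems can be joined by changes of one index at a time: pass through the system which uses, for each $j$, the data with the smaller $h_j(0)$. A system at $p$ also serves at nearby points. Thus $\tilde f$ is well defined on $\widehat W$. If $p_j\in A_j$, we may take $\Phi_j(z,t)=z$. Then $F=f\circ\Phi$, so $\tilde f=f$ near $p$.
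\end{proof}

\subsection{General crosses}
We use the classical cross theorem \cite{AZ}. Let $A_j'$ be nonempty locally pluriregular subsets of balls $U_j$. Then a function on $\bigcup_jA'_1\times\dots\times U_j\times\dots\times A'_q$ which is holomorphic in each free variable extends holomorphically to $\{\sum\omega(z_j,A'_j,U_j)<1\}$.

We also use a theorem of Bedford and Taylor \cite{BT}. Every set is locally pluriregular at all its points outside a locally pluripolar subset, and removing a locally pluripolar set does not affect local pluriregularity. Such subsets will be removed without comment when the cross theorem is applied.

For $a\in A_j$ let $f_a$ be the restriction of $f$ to $\{z_j=a\}$. The pairs $(a,f_a)$ lie in a second countable space, with the compact-open topology on the second factor. Call $a$ {\it good} if, for every neighborhood $\mathcal U$ of $(a,f_a)$, the set $\{a'\in A_j:(a',f_{a'})\in\mathcal U\}$ is locally pluriregular at $a$. The other points form a locally pluripolar set $P_j$. Put $A_j^\circ=A_j\setminus P_j$.

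\smallskip
\noindent{\bf Step 1:} {\it Extension near a point $a\in\prod A_j^\circ$.}
Choose a chart around $f(a)$ and small balls $U_j\ni a_j$. The points $a'\in A_j\cap U_j$ for which $f_{a'}$ sends $\prod_{i\ne j}\overline U_i$ into the chart form a set $A'_j$ that is locally pluriregular at $a_j$. The cross theorem gives a holomorphic map $F$ into $Z$, on a product of balls around $a$, equal to $f$ on $\prod A_j'$.

By uniqueness from nonpluripolar sets, $F=f$ on the slices through points of the $A_j'$. These meet every slice of $W$ in a nonpluripolar set. So $F=f$ on $W$ near $a$.

\smallskip
\noindent{\bf Step 2:} {\it Extension along a good slice.}
Let $a\in A_1^\circ$. Consider the set of $w\in\prod_{i>1}D_i$ such that some holomorphic map near $(a,w)$ agrees with $f$ on $\{z_1\in A_1\}$. It is open, and it is nonempty by Step 1.

It is also closed. Around a limit point take a ball $V'$ whose closure is sent by $f_a$ into a chart. We already have an extension, with values in the chart, on some $U\times V$ with $a\in U$ and $V\subset V'$ open. The set $A'$ of $a'\in A_1\cap U$ such that $f_{a'}(\overline{V'})$ lies in the chart is locally pluriregular at $a$. The cross theorem for $(A'\times V')\cup(U\times V)$ gives an extension near $\{a\}\times V'$. By the identity principle in $w$, it agrees with $f$ on $\{z_1\in A_1\}$.

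These germs are unique, so they glue along the slice. The same holds for the other indices.

\smallskip
\noindent{\bf Step 3:} {\it Conclusion.}
Take domains $D'_j\Subset D_j$ meeting $A_j^\circ$. By Step 2, each $a\in A_j^\circ\cap D_j'$ lies in a ball $U_a\subset D_j'$ such that $f$ has a holomorphic extension to $\{z_j\in U_a\}\cap\prod D_i'$. By uniqueness on slices, this extension equals $f$ at all points of $W$ in its domain. Each component of an intersection of two such domains meets $W$ in a nonpluripolar set. So the extensions glue to a holomorphic map $F$ on an open cross.

Proposition \ref{open} extends $F$ almost meromorphically to a set containing
\[
\widehat W'=\Big\{z\in\prod D'_j:\ \sum_j\omega(z_j,A_j^\circ\cap D_j',D_j')<1\Big\}.
\]
For locally pluriregular $A$ and $c\le1$, every component of $\{\omega(\cdot,A,D)<c\}$ meets $A$; see \cite[Proposition 3.5]{Ng}. Moving one variable at a time, we see that every component of $\widehat W'$ meets $\prod A_j^\circ$. Hence the extensions are compatible as the $D_j'$ increase to $D_j$.

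The functions $\omega(\cdot,A_j^\circ\cap D_j',D_j')$ decrease to a plurisubharmonic function which is at most $1$ and vanishes on $A_j$. So the sets $\widehat W'$ cover $\widehat W$, and we obtain an almost meromorphic $\tilde f$ on $\widehat W$. It is holomorphic near the good slices, and there it equals $f$ on $W$.

Every component of the intersection of $\widehat W'$ with a slice of $W$ meets a good slice of another index. By the identity principle on that component, $\tilde f=f$ wherever $\tilde f$ is holomorphic. The assertions on $S=S(\tilde f)$ follow from Theorem \ref{analytic} and Theorem A. \hfill$\square$

\medskip
\noindent{\bf Concluding remarks.}
For $N=2$, Theorem B treats the interior cross problem of \cite{Ng} for every compact complex surface. The number of factors cannot be kept equal to two for larger targets. Kato constructed a compact threefold and a holomorphic mapping into it, defined outside a ball of $\C^2$, which is singular at every point of the sphere (see \cite[\S1]{IS}).

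The first alternative in 3) is needed, because of the manifolds with a global spherical shell \cite{Ka}. We do not obtain a full classification of the exceptional manifolds that contain rational curves. We also do not decide whether the germ $(Y,o)$ must be a quotient singularity, and we have not treated boundary crosses.

\end{document}
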